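\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{On Rational Points of Contractible Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth contractible variety over a number field has a zero-cycle of
degree one. We show that it need not have a rational point. For every
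prime $p$ we construct a smooth, geometrically rational affine variety
$X$ over $\BQ$ such that $X(\BC)$ is contractible and $X(\BQ_p)$ is
empty. As a corollary, we determine the sets of places at which a
contractible variety can fail to have points.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{SEC1}

\subsection{Contractible varieties}

A smooth variety $X$ over a number field $k$ is called
{\it contractible\/} if the manifold $X(\BC)$ is contractible for every
embedding $k\hookrightarrow\BC$. Affine spaces and their forms are
contractible. Ramanujam \cite{R} found the first example of another
kind, and many are known today; see the surveys \cite{Z} and \cite{AO}.
We are concerned with the most basic arithmetic question about these
varieties.

\begin{question}\label{Q1}
Does every smooth contractible variety over a number field have a
rational point? Does it at least have a point over every completion?
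\end{question}

There are good reasons to hope so. At almost all primes, the trace
formula shows that the reduction of $X$ has exactly as many points as an
affine space. Standard arguments also give the following.

\begin{prop}\label{PROP1}
Let $X$ be a smooth contractible variety over a number field $k$. Then
$X(k_v)\ne\emptyset$ for all archimedean places $v$ and for all but
finitely many finite places $v$. Moreover, $X$ has a zero-cycle of degree
one.
\end{prop}

\begin{proof}
At a real place, complex conjugation is an involution of a contractible
manifold, so it has a fixed point by Smith theory. The assertion on finite
places follows from the Lang--Weil estimates and Hensel's lemma. Finally,
let $\overline X$ be a smooth compactification with normal crossing
boundary $\partial$. The top Chern class of
$T_{\overline X}(-\log\partial)$ has degree $\chi(X(\BC))=1$, and a
zero-cycle on $\overline X$ can be moved off $\partial$.
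\end{proof}

Question \ref{Q1} is close to two well-known problems. One is to
understand the forms of $\A^n$ (see \cite{Kr}), which in characteristic
zero are trivial for $n\le2$ \cite{Ka}. The other is Serre's question
\cite{S} whether a finite $\ell$-group acting on $\A^n_k$ has a rational
fixed point; here the fixed locus is smooth and acyclic modulo $\ell$.
Esnault and Nicaise \cite{EN} answered Serre's question positively over
certain henselian fields, and Haution \cite{H} obtained further fixed
point theorems. In the opposite direction, Colliot-Th\'el\`ene and Coray
\cite{CC} found conic bundle surfaces over $p$-adic fields with a
zero-cycle of degree one and no rational point. To our knowledge, no
contractible variety without points was known over any number field or
$p$-adic field.

Our main theorem answers both parts of Question \ref{Q1} negatively.

\begin{thm}\label{THM1}
Let $k$ be a number field and $v$ a finite place of $k$. There is a
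smooth, contractible, geometrically rational affine variety $X$ over $k$
such that
\begin{equation}
X(k_v)=\emptyset .
\end{equation}
One can take $X$ to be a complete intersection of codimension $46$ in an
affine space, and to contain as a closed subvariety any given affine
$k$-variety $V$ with $V(k_v)=\emptyset$.
\end{thm}

In particular $X(k)=\emptyset$. The theorem shows that the local
statements of Proposition \ref{PROP1} cannot be improved.

\begin{cor}\label{COR1}
A set $\Sigma$ of places of $k$ is equal to $\{v: X(k_v)=\emptyset\}$ for
some smooth contractible $k$-variety $X$ if and only if $\Sigma$ is finite
and contains no archimedean place.
\end{cor}

The zero-cycle of degree one cannot be supported on points of bounded
degree either.

\begin{cor}\label{COR2}
For every $d$, there is a smooth contractible affine variety over $\BQ$
with no point over any number field of degree at most $d$.
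\end{cor}

Lastly, a positive answer to Serre's question would have to use more about
$\A^n$ than its homotopy type and its rationality.

\begin{cor}\label{COR3}
There is a smooth, contractible, $\BQ$-rational affine variety over $\BQ$
with an involution that has no rational fixed point.
\end{cor}

\subsection{Basic strategy}

We start with an affine space and remove its $k_v$-points one stratum at a
time. At each step we pass to the total space of a smooth family. Over the
given stratum $S$, the general fiber is a twisted form of a fixed variety,
and none of the twists that occur at $k_v$-points has a $k_v$-point. Over
the remaining points the fiber is an affine space. The new fibers have a
lot of cohomology, and the twisting is chosen so that none of it survives
in the total space.

The twisting comes from the norm form $N$ of a field extension of degree
$n$ in which $v$ is inert. Over $\BC$, the form $N$ defines a union of $n$
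hyperplanes in $\BP^{n-1}$, and the nontrivial local systems attached to
$\sqrt[n]{N}$ have no cohomology on the complement. Over $k_v$, the
nonzero values of $N$ have valuation divisible by $n$. To use these two
facts, we need strata that are fibered over projective spaces.

\begin{defn}\label{DEF1}
A morphism $\varphi: S\to\BP^{n-1}$ is {\it uniform\/} if it is surjective
and the sheaves $R^j\varphi_!\F_\ell$ on $\BP^{n-1}(\BC)$ are constant for
all $j$ and all primes $\ell$.
\end{defn}

\begin{thm}\label{THM2}
For every $n\ge2$, there is a filtration
\begin{equation}
\emptyset=Z_0\subset Z_1\subset\dots\subset Z_{n+3}=\A^{n^2+2n}
\end{equation}
by closed subvarieties defined over $\BQ$, such that $Z_1$ has a uniform
morphism to $\BP^n$ and $Z_i\setminus Z_{i-1}$ has a uniform morphism to
$\BP^{n-1}$ for $i\ge2$.
\end{thm}

\begin{thm}\label{THM3}
Let $n=ab$, where $a,b\ge3$ are coprime. Let $B\subset\A^M$ be a smooth
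contractible closed subvariety over $k$. Let $Z\subset Z'\subset B$ and
$V\subset\A^M$ be closed subvarieties with $Z(k_v)=V(k_v)=\emptyset$.
Suppose that $S=Z'\setminus Z$ has a uniform morphism
$\varphi:S\to\BP^{n-1}$ over $k$.

Then, for some $d$, there is a subscheme $X\subset B\times\A^{d+2}$ cut
out by two equations such that the projection $f:X\to B$ is smooth of
relative dimension $d$ and the following hold.
\begin{enumerate}
\item $X$ has no $k_v$-point over $Z'$.
\item The fibers of $f$ over $B\setminus Z'$ are affine spaces.
\item $X$ is contractible and is geometrically birational to
$B\times\A^d$.
\item $f$ has a section over $Z$, and its fiber over each $k$-point of $S$
contains a closed copy of $V$.
\end{enumerate}
\end{thm}

Theorem \ref{THM1} follows by combining these two theorems for the
consecutive integers $20=4\cdot5$ and $21=3\cdot7$. We prove Theorem
\ref{THM2} in Section \ref{SEC2}, study the model fiber in Section
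\ref{SEC3} and prove Theorem \ref{THM3} in Section \ref{SEC4}. The main
theorem and its corollaries are deduced in Section \ref{SEC5}.

Several ingredients are borrowed. Our way of making fibers jump is a
variant of the affine modifications of Kaliman and Zaidenberg \cite{KZ}.
Cyclic covers of coprime degrees are a standard source of contractible
varieties; see \cite{KR} and \cite{Z}. The idea of playing several primes
against each other goes back to the construction of fixed point free
actions on contractible spaces by Conner and Floyd \cite{CF} and Oliver
\cite{O}. The stratum $Z_1$ is Jouanolou's affine model of $\BP^n$
\cite{J}.

\subsection{Some questions}

Our examples are geometrically rational, but we do not determine their
geometric isomorphism type. So we leave the following open.

\begin{question}
Does every form of an affine space over a number field have a rational
point?
\end{question}

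The obstruction in Theorem \ref{THM1} is local, and our method says nothing
about global ones.

\begin{question}
Do smooth contractible varieties satisfy the Hasse principle?
\end{question}

We have made no attempt to keep $\dim X$ small. It would be interesting to
know the least dimension in which Question \ref{Q1} has a negative answer.

\subsection{Conventions}

\begin{enumerate}
\item A variety is a reduced separated scheme of finite type over a field.
It may be reducible or empty.
\item We also write $v$ for the normalized valuation of $k_v$, and we fix
$\pi\in\CO_k$ with $v(\pi)=1$.
\item Topological statements refer to complex points with the classical
topology, and are meant to hold for every embedding
$k\hookrightarrow\BC$. The varieties we construct do not depend on the
embedding.
\item We often use the following fact. If $f$ is smooth of relative
dimension $d$ with nonempty connected fibers, then
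$R^{2d}f_!\F_\ell=\F_\ell$. If the fibers are contractible, the other
$R^if_!\F_\ell$ vanish.
\end{enumerate}

\section{Proof of Theorem \ref{THM2}}\label{SEC2}

Suppose that a general linear group acts on a nonempty variety $S$, and
that $\varphi$ is an equivariant morphism from $S$ to a projective space on
which the group acts transitively. Then $\varphi$ is a topological fiber
bundle over a simply connected base, so it is uniform. All the morphisms
below are of this kind, although the action changes from one stratum to
another.

We identify $\A^{n^2+2n}$ with the space of $(n+1)\times(n+1)$ matrices of
trace one, written as
\begin{equation}\label{E21}
\begin{pmatrix}1-\tr A&\rho\\ \kappa&A\end{pmatrix}.
\end{equation}
Here $A$ is an $n\times n$ matrix, $\rho$ is a row and $\kappa$ is a
column.

Let $Z_1$ be the closed subvariety of matrices of rank one. Taking the
image of a matrix gives a morphism $Z_1\to\BP^n$, equivariant for
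conjugation by $\GL_{n+1}$. Note that a matrix \eqref{E21} with
$\kappa=\rho=0$ lies in $Z_1$ if and only if
\begin{equation}\label{E22}
A=0\qquad\text{or}\qquad \rank A=\tr A=1 .
\end{equation}

Let $Z_2=Z_1\cup\{\kappa=\rho=0,\ \rank A\le1\}$. By \eqref{E22},
\begin{equation}
Z_2\setminus Z_1=\{\kappa=\rho=0,\ \rank A=1,\ \tr A\ne1\}.
\end{equation}
The image of $A$ gives a morphism to $\BP^{n-1}$, equivariant for
conjugation by $\GL_n$.

For $2\le j\le n$, let $Z_{j+1}$ be the union of $Z_2$ and the set where
$\kappa=\rho=0$ and the last $n-j$ columns of $A$ vanish. Then
$Z_{j+1}\setminus Z_j$ is the set where $\kappa=\rho=0$, $\rank A\ge2$ and
the last nonzero column of $A$ is the $j$-th one. This column gives a
morphism to $\BP^{n-1}$, equivariant for left multiplication of $A$ by
$\GL_n$.

We have now reached $Z_{n+1}=Z_1\cup\{\kappa=\rho=0\}$. Let
$Z_{n+2}=Z_1\cup\{\kappa=0\}$, and let $Z_{n+3}$ be the whole space. The
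last two strata are
\begin{equation}
\{\kappa=0,\ \rho\ne0\}\setminus Z_1
\qquad\text{and}\qquad \{\kappa\ne0\}\setminus Z_1 .
\end{equation}
They map to $\BP^{n-1}$ by $[\rho]$ and $[\kappa]$, respectively. Both maps
are equivariant for conjugation by $\GL_n\subset\GL_{n+1}$. All the strata
are nonempty, so the theorem is proved. \qed

\section{The Model Fiber}\label{SEC3}

\subsection{Preliminaries}

For each $m\ge1$, fix a monic polynomial $q_m\in\CO_k[x]$ of degree $m$
that is irreducible modulo $v$. Let $\theta$ be a root and put
\begin{equation}
N_m(w)=N_{k(\theta)/k}(w_1+w_2\theta+\dots+w_m\theta^{m-1}).
\end{equation}
Over $\BC$, the form $N_m$ is a product of $m$ independent linear forms.
The extension $k_v(\theta)/k_v$ is unramified of degree $m$, with integral
basis $1,\theta,\dots,\theta^{m-1}$. Hence
\begin{equation}\label{E31}
v(N_m(w))=m\min_i v(w_i)\qquad\text{for } w\in k_v^m .
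\end{equation}
Fix $n=ab$ as in Theorem \ref{THM3}, and write $N=N_n$ and $q=q_n$. Since
$q$ has no root modulo $v$,
\begin{equation}\label{E32}
v(q(x)+\alpha)=n\min(0,v(x))\qquad\text{for } x\in k_v,\
\alpha\in\pi\CO_k .
\end{equation}

We need the $p$-adic \L ojasiewicz inequality \cite[\S3]{DD} in the
following form. Let $H_1,H_2$ be polynomials over $k_v$ and let
$K\subset k_v^m$ be compact and open. If every zero of $H_1$ in $K$ is a
zero of $H_2$, then $|H_1|\ge c|H_2|^e$ on $K$ for some $c>0$ and some
integer $e\ge1$. (The case of $k_v$ reduces to that of $\BQ_p$ by taking
norms.)

\begin{lem}\label{LEM1}
Let $C\subset\A^M$ be a closed $k$-subvariety with $C(k_v)=\emptyset$.
There is a polynomial $G$ over $k$ that vanishes on $C$ and satisfies
\begin{equation}\label{E33}
v(G(s))<0\quad\text{and}\quad v(G(s))\equiv-1\pmod n
\qquad\text{for all } s\in k_v^M .
\end{equation}
\end{lem}

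\begin{proof}
Let $c_1,\dots,c_m$ generate the ideal of $C$ and let
$H=N_m(c_1,\dots,c_m)$. Then $H$ vanishes on $C$, and it has no zero in
$k_v^M$ by \eqref{E31}. Apply the \L ojasiewicz inequality to the
homogenization of $H$ and the homogenizing variable, on the unit sphere of
$k_v^{M+1}$. This gives
\begin{equation}
|H(s)|\ge c\,\|s\|^{-e},\qquad\text{where }
\|s\|=\max(1,|s_1|,\dots,|s_M|).
\end{equation}
We have $|N_{M+1}(1,s)|=\|s\|^{M+1}$. So for $j$ large, the polynomial
$G_0=\pi^{-j}H\cdot N_{M+1}(1,s)^e$ satisfies $|G_0|\ge1$ on $k_v^M$. Take
$G=\pi^{-1}G_0^n$.
\end{proof}

\subsection{Definition and arithmetic of the model}\label{SEC32}

Fix a polynomial $G$ satisfying \eqref{E33}. Take variables
$x_1,x_2,\eta,\zeta\in\A^1$, $s\in\A^M$ and $u_1,u_2\in\A^n$. For
$\alpha_1,\alpha_2\in\pi\CO_k$, put
\begin{equation}\label{E34}
\begin{gathered}
A_i=G(s)\bigl(N(u_i)-\pi^{-1}\bigr),\\
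g_1=A_1\cdot(q(x_2)+\alpha_1),\qquad g_2=A_2\cdot(q(x_1)+\alpha_2).
\end{gathered}
\end{equation}
The {\it model fiber\/} is the scheme $Y$ defined by
\begin{equation}\label{E35}
x_1-g_1=\eta^a,\qquad x_2-g_2=\zeta^b .
\end{equation}
Either equation alone defines an affine space, since $g_i$ does not involve
$x_i$.

We choose $\alpha_1,\alpha_2$ so that the equations \eqref{E35} have
independent differentials along $Y$. This is possible for the following
reason. Where $A_1A_2=0$, their Jacobian determinant with respect to
$(x_1,x_2)$ is $1$. On the open set $A_1A_2\ne0$, the scheme $Y$ is the
fiber over $(\alpha_1,\alpha_2)$ of the morphism
\begin{equation}
\left(\frac{x_1-\eta^a}{A_1}-q(x_2),\
\frac{x_2-\zeta^b}{A_2}-q(x_1)\right).
\end{equation}
As $(\pi\CO_k)^2$ is Zariski dense in $\A^2$, generic smoothness provides
a good choice.

\begin{lem}\label{LEM2}
Let $x_1,x_2,s,u_1,u_2$ have coordinates in $k_v$. Then either
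$v(x_1-g_1)$ is an integer not divisible by $a$, or $v(x_2-g_2)$ is an
integer not divisible by $b$.
\end{lem}

\begin{proof}
By symmetry we may assume $v(x_1)\ge v(x_2)$. By \eqref{E31}, the valuation
of $N(u_1)-\pi^{-1}$ is either $-1$ or a negative multiple of $n$. Together
with \eqref{E32} and \eqref{E33}, this shows that $v(g_1)$ is congruent to
$-1$ or $-2$ modulo $n$, and that
\begin{equation}
v(g_1)<n\min(0,v(x_2))\le v(x_2)\le v(x_1).
\end{equation}
So $v(x_1-g_1)=v(g_1)$, which is not divisible by $a$ because $a\ge3$.
\end{proof}

\subsection{Topology of the model}

We now work over $\BC$. Let $\omega\in\mu_n$ act on $Y$ by
\begin{equation}\label{E36}
(\eta,\zeta)\mapsto(\omega^{-b}\eta,\ \omega^{-a}\zeta),
\end{equation}
fixing the other coordinates. Choose $u_0\in\BC^n$ with
$N(u_0)=\pi^{-1}$. Then
\begin{equation}
\Lambda=\{x_1=x_2=\eta=\zeta=0,\ u_1=u_2=u_0\}\cong\BC^M
\end{equation}
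is contained in $Y$ and is fixed pointwise. Pick $y_0\in\Lambda$.

\begin{lem}\label{LEM3}
The smooth variety $Y$ has the following properties.
\begin{enumerate}
\item $Y$ is connected.
\item Let $\gamma$ generate $\mu_n$. Then $\gamma-1$ is invertible on
$H^i_c(Y,\F_\ell)$ for every prime $\ell$ and every $i<2\dim Y$.
\item Every $\mu_n$-invariant homomorphism from $\pi_1(Y,y_0)$ to a group
is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Since $a$ and $b$ are coprime, the subgroup $\mu_a$ acts faithfully on
$\eta$ and fixes $\zeta$. Thus $Y/\mu_a$ is defined by the second equation
of \eqref{E35} in the variables other than $\eta$, and it is an affine
space. Likewise $Y/\mu_b$ is an affine space. The cyclic cover
$Y\to Y/\mu_a$ is totally ramified at $y_0$, which proves (1).

One of $a$ and $b$ is prime to $\ell$; call it $c$. For $i<2\dim Y$ we get
\begin{equation}
H^i_c(Y,\F_\ell)^{\mu_n}\subset H^i_c(Y,\F_\ell)^{\mu_c}
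=H^i_c(Y/\mu_c,\F_\ell)=0 .
\end{equation}
So $\gamma-1$ is injective on a finite-dimensional vector space, which
proves (2).

Let $R=Y\cap\{\eta=0\}$. It is smooth, being the fixed locus of $\mu_a$.
Eliminating $x_1$ exhibits $R$ as a cyclic cover of degree $b$ of the
affine space with coordinates $(x_2,s,u_1,u_2)$. This cover is totally
ramified at $y_0$, so $R$ is irreducible. Hence $Y\to Y/\mu_a$ is branched
along a smooth irreducible hypersurface of an affine space. The fundamental
group of the complement of this hypersurface is normally generated by a
meridian, which we take near the image of $y_0$. It surjects onto the
orbifold fundamental group $\pi_1(Y,y_0)\rtimes\mu_a$, and the meridian
maps to a generator of the factor $\mu_a$. Therefore
$\pi_1(Y,y_0)\rtimes\mu_a$ is normally generated by $\mu_a$. A
$\mu_a$-invariant homomorphism on $\pi_1(Y,y_0)$ extends to the semidirect
product so as to be trivial on $\mu_a$. It is therefore trivial, which
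proves (3).
\end{proof}

\section{Proof of Theorem \ref{THM3}}\label{SEC4}

\subsection{Construction of the family}

Put
\begin{equation}
T=\BP^{n-1}\setminus\{N=0\},\qquad S^\circ=\varphi^{-1}(T),\qquad
D=Z'\setminus S^\circ .
\end{equation}
Then $S^\circ$ is nonempty and $D=Z\cup\varphi^{-1}\{N=0\}$ is closed in
$B$. By \eqref{E31}, we have $D(k_v)=\emptyset$. Apply Lemma \ref{LEM1} to
$C=D\cup V$ to obtain $G$, and let $g_1$, $g_2$ and $Y$ be as in
\ref{SEC32}. We write $t$ for a point of $B\subset\A^M$.

We first represent $\varphi$ by regular functions. Consider the submodule
of $\CO(Z')^n$ consisting of the vectors that vanish on $Z$ and lie on the
line $\varphi(t)$ at each $t\in S$. For each $t\in S$, it has an element
that is nonzero at $t$. Indeed, there is $h\in\CO(Z')$, vanishing on $Z$
but not at $t$, such that $\varphi^*\CO(-1)$ is trivial on $\{h\ne0\}$, and
we can multiply a generator by a high power of $h$. Take generators
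$W_1,\dots,W_m$ of this module and lift them to $\CO(B)^n$.

Choose a linear form $\wt N$ on $(k^n)^{\otimes n}$ with
$\wt N(w^{\otimes n})=N(w)$. For $y,z\in\A^m$, define
\begin{equation}
\begin{split}
P(t,y)&=\wt N\Bigl(\bigl(\textstyle\sum_i y_iW_i(t)^{\otimes b}
\bigr)^{\otimes a}\Bigr),\\
Q(t,z)&=\wt N\Bigl(\bigl(\textstyle\sum_i z_iW_i(t)^{\otimes a}
\bigr)^{\otimes b}\Bigr).
\end{split}
\end{equation}
Let $t\in S$ and $\varphi(t)=[w]$. Then $W_i(t)=\lambda_iw$ with the
$\lambda_i$ not all zero, and
\begin{equation}\label{E41}
P(t,y)=N(w)\Bigl(\sum_i\lambda_i^by_i\Bigr)^a,\qquad
Q(t,z)=N(w)\Bigl(\sum_i\lambda_i^az_i\Bigr)^b .
\end{equation}
It follows from this and the vanishing of the $W_i$ on $Z$ that $P$ and $Q$
vanish identically over $D$.

Let $h_1,\dots,h_c$ and $e_1,\dots,e_{c'}$ generate the ideals of $D$ and
$Z'$ in $\CO(B)$, respectively. Take further variables
$\xi_1,\dots,\xi_c\in\A^M$ and $r,r'\in\A^{c'}$, and substitute
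\begin{equation}\label{E42}
s=t+\sum_jh_j(t)\,\xi_j
\end{equation}
in $g_1$ and $g_2$. Let $\A^{d+2}$ be the affine space with coordinates
$(x_1,x_2,y,z,\xi,u_1,u_2,r,r')$. We define $X\subset B\times\A^{d+2}$ by
\begin{equation}\label{E43}
\begin{split}
x_1-g_1&=P(t,y)+\sum_je_j(t)\,r_j,\\
x_2-g_2&=Q(t,z)+\sum_je_j(t)\,r'_j .
\end{split}
\end{equation}

\subsection{The fibers}\label{SEC42}

There are three kinds of geometric fibers.

If $t\notin Z'$, then some $e_j(t)$ is nonzero and we can solve
\eqref{E43} for $r_j$ and $r'_j$. The fiber is an affine space.

If $t\in D$, then $s=t$ and hence $G(s)=0$. The right-hand sides of
\eqref{E43} vanish as well. So the equations read $x_1=x_2=0$, and the
fiber is again an affine space.

If $t\in S^\circ$, we scale $w$ so that $N(w)=1$ and put
\begin{equation}\label{E44}
\eta=\sum_i\lambda_i^by_i,\qquad \zeta=\sum_i\lambda_i^az_i .
\end{equation}
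Some $\lambda_i$ and some $h_j(t)$ are nonzero. Hence \eqref{E42} and
\eqref{E44} define a surjective affine-linear map from $\A^{d+2}$ to the
ambient space of $Y$. By \eqref{E41}, it pulls \eqref{E35} back to
\eqref{E43}. The fiber is the product of $Y$ and an affine space.

In each case the two equations have independent differentials along the
fiber. So $f$ is smooth of relative dimension $d$, and its fibers are
nonempty and connected. We have also proved (2).

To prove (1), suppose that $X$ has a $k_v$-point over $t\in Z'(k_v)$. Then
$t\in S^\circ$, and we can take $w$ and the $\lambda_i$ in \eqref{E41} to
be defined over $k_v$. By \eqref{E31}, \eqref{E41} and \eqref{E43}, the
element $x_1-g_1$ is zero or has valuation divisible by $a$. Similarly,
$x_2-g_2$ is zero or has valuation divisible by $b$. This contradicts Lemma
\ref{LEM2}.

For (4), note that $Z\times\{0\}\subset X$. If $t\in S(k)$, then
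$t\in S^\circ$ and $h_j(t)\ne0$ for some $j$. Send $s\in V$ to the point
with $\xi_j=(s-t)/h_j(t)$ and all other coordinates zero. Since $G$
vanishes on $V$, this is a closed embedding of $V$ into $f^{-1}(t)$.

It remains to prove (3). For the rest of this section we work over $\BC$.

\subsection{Cohomology}\label{SEC43}

Since $N$ is a product of independent linear forms, $T$ and
$\wt T=\{w\in\BC^n:N(w)=1\}$ are algebraic tori, and $\wt T\to T$ is a
connected covering with group $\mu_n$. A finite-dimensional
$\F_\ell[\mu_n]$-module $L$ thus defines a local system $\CL$ on $T$.

\begin{lem}\label{LEM4}
If $\gamma-1$ is invertible on $L$ for a generator $\gamma$ of $\mu_n$,
then $H^*_c(S^\circ,\varphi^*\CL)=0$.
\end{lem}

\begin{proof}
The torus $T$ is aspherical, and the abelian group $\pi_1(T)$ contains an
element mapping to $\gamma$. This element is central, so it acts trivially
on $H_*(T,\CL)$. Thus $\gamma-1$ is both zero and invertible on
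$H_*(T,\CL)$, and this group vanishes. By Poincar\'e duality,
$H^*_c(T,\CL)=0$.

Since $\varphi$ is uniform, each sheaf
$R^j\varphi_!\varphi^*\CL=\CL\otimes R^j\varphi_!\F_\ell$ on $T$ is a direct
sum of copies of $\CL$. The Leray spectral sequence finishes the proof.
\end{proof}

Let $\wt S=S^\circ\times_T\wt T$. The $\lambda_i$ are regular functions on
$\wt S$. Replacing $w$ by $\omega w$ multiplies them by $\omega^{-1}$, so
it transforms \eqref{E44} according to \eqref{E36}. The description of the
fibers in \ref{SEC42} therefore globalizes to a locally trivial bundle of
affine spaces
\begin{equation}\label{E45}
f^{-1}(S^\circ)\longrightarrow E=(\wt S\times Y)/\mu_n .
\end{equation}

Fix a prime $\ell$ and let $i<2d$. The stalks of $R^if_!\F_\ell$ vanish
outside the locally closed set $S^\circ$, since the fibers there are affine
spaces. By \eqref{E45}, the restriction of this sheaf to $S^\circ$ is
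$\varphi^*\CL$, where $L=H^j_c(Y,\F_\ell)$ for some $j<2\dim Y$. Lemmas
\ref{LEM3}(2) and \ref{LEM4} give
\begin{equation}
H^*_c(B,R^if_!\F_\ell)=H^*_c(S^\circ,\varphi^*\CL)=0 .
\end{equation}
As $R^{2d}f_!\F_\ell=\F_\ell$, we obtain
$H^*_c(X,\F_\ell)\cong H_c^{*-2d}(B,\F_\ell)$. By Poincar\'e duality, $X$
has the $\F_\ell$-homology of $B$, which is that of a point. This holds for
every $\ell$, and the integral homology of $X$ is finitely generated. Hence
$X$ has the integral homology of a point.

\subsection{The fundamental group}

Over $\BC$, the morphism $f$ has a global section $\sigma$: set
$u_1=u_2=u_0$ and let all the other fiber coordinates be zero. Since $B$ is
simply connected, every loop in $\sigma(B)$ is trivial in $\pi_1(X)$.
Recall also that the fundamental group of a nonempty Zariski open subset of
$X$ surjects onto $\pi_1(X)$.

Suppose first that $Z'\ne B$. Over a nonempty open set $\{e_j\ne0\}$, the
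morphism $f$ is a trivial bundle of affine spaces. Every loop in its total
space is homotopic to a loop in $\sigma(B)$. So $\pi_1(X)=1$.

Suppose now that $Z'=B$. Then $S^\circ$ is open in $B$, hence smooth and
connected. We claim that the monodromy $\pi_1(S^\circ)\to\mu_n$ of $\wt S$
is surjective. Take a prime $\ell\equiv1\pmod n$. If the claim failed, some
nontrivial character $\mu_n\to\F_\ell^*$ would give a constant local system
on $S^\circ$, contrary to Lemma \ref{LEM4}.

The bundle $E\to S^\circ$ has the constant section $y_0$, so \eqref{E45}
gives
\begin{equation}
\pi_1(f^{-1}(S^\circ))=\pi_1(E)=\pi_1(Y,y_0)\rtimes\pi_1(S^\circ),
\end{equation}
where $\pi_1(S^\circ)$ acts through its quotient $\mu_n$. The image of
$\sigma$ in $E$ is a section with values in the affine space $\Lambda$, so
it is homotopic to the constant section. Therefore the factor
$\pi_1(S^\circ)$ maps trivially to $\pi_1(X)$. It follows that
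$\pi_1(Y,y_0)\to\pi_1(X)$ is surjective and $\mu_n$-invariant. By Lemma
\ref{LEM3}(3), $\pi_1(X)=1$.

In both cases $X$ is simply connected and acyclic. It is contractible by
the theorems of Hurewicz and Whitehead.

\subsection{The birational type}

Choose linear coordinates $u_{i1},\dots,u_{in}$ in which
$N(u_i)=u_{i1}\cdots u_{in}$. The variable $u_{i1}$ occurs only in the
$i$-th equation of \eqref{E43}, and it occurs there linearly. Up to sign,
its coefficient is
\begin{equation}
G(s)\,u_{i2}\cdots u_{in}\,(q(x_{3-i})+\alpha_i).
\end{equation}
This is not identically zero, because $s$ takes all values when
$t\notin D$. Solving for $u_{11}$ and $u_{21}$, we identify a nonempty open
subset of the irreducible variety $X$ with an open subset of $B\times\A^d$.
This completes the proof of Theorem \ref{THM3}. \qed

\section{Proof of Theorem \ref{THM1} and Its Corollaries}\label{SEC5}

\subsection{Proof of Theorem \ref{THM1}}

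Embed $V$ as a closed subvariety of $\A^m$, and regard it as a subvariety
of $X_0=\A^{440}\times\A^m$. Apply Theorem \ref{THM2} with $n=20$ and take
the product with $\A^m$. We get a filtration
\begin{equation}
\emptyset=Z_0\subset Z_1\subset\dots\subset Z_{23}=X_0
\end{equation}
whose strata have uniform morphisms to $\BP^{20}$ or $\BP^{19}$.

We construct by induction smooth morphisms $p_i:X_i\to X_0$, starting from
the identity, with these properties:
\begin{enumerate}
\item[(a)] $X_i$ is a contractible, geometrically rational complete
intersection of codimension $2i$ in an affine space;
\item[(b)] $p_i^{-1}(Z_i)$ has no $k_v$-point;
\item[(c)] over $X_0\setminus Z_i$, the complex $R(p_i)_!\F_\ell$ is a
shift of the constant sheaf $\F_\ell$ for every $\ell$;
\item[(d)] if $i\ge1$, then $p_i^{-1}(Z_i)$ contains a closed copy of $V$.
\end{enumerate}

Given $X_i$ with $i<23$, put $B=X_i$, $Z=p_i^{-1}(Z_i)$ and
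$Z'=p_i^{-1}(Z_{i+1})$. By (c), the composite of
$p_i:Z'\setminus Z\to Z_{i+1}\setminus Z_i$ with the uniform morphism of
that stratum is again uniform. So Theorem \ref{THM3} applies, with
$(a,b)=(3,7)$ if $i=0$ and $(a,b)=(4,5)$ otherwise. We use the given $V$
when $i=0$ and the empty variety afterwards. Let $X_{i+1}$ be the resulting
variety and $p_{i+1}=p_i\circ f$.

Properties (a), (b) and (c) for $X_{i+1}$ follow from parts (3), (1) and
(2) of Theorem \ref{THM3}. Property (d) follows from part (4): for $i=0$ we
use a $k$-point of $Z_1$, and for $i>0$ we use the section over $Z$.

Since $Z_{23}=X_0$, the variety $X=X_{23}$ has all the required
properties. \qed

\subsection{Proof of Corollary \ref{COR1}}

The condition is necessary by Proposition \ref{PROP1}. Conversely, let
$v\in\Sigma$. Choose $c_1,c_2\in k^*$ such that none of $c_1$, $c_2$ and
$c_1c_2$ is a square in $k_v$. One of the three is a square at every finite
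place of odd residue characteristic where $c_1$ and $c_2$ are units. By
weak approximation, there is $c_3\in k^*$ that is not a square in $k_v$ but
is a square at the finitely many remaining places other than $v$. Then
\begin{equation}
V_v=\{(x^2-c_1)(x^2-c_2)(x^2-c_1c_2)(x^2-c_3)=0\}\subset\A^1
\end{equation}
has points at all places except $v$. The same is true of the variety
$X_v\supset V_v$ given by Theorem \ref{THM1}. Take
$X=\prod_{v\in\Sigma}X_v$. \qed

\subsection{Proof of Corollary \ref{COR2}}

Fix a prime $p$. The compositum $K$ of all extensions of $\BQ_p$ of degree
at most $d$ is finite over $\BQ_p$. So $K=k_v$ for some number field $k$
and place $v$. Let $X$ be given by Theorem \ref{THM1} and let
$X'=\Res_{k/\BQ}X$. Over $\BC$, the variety $X'$ is the product of the
conjugates of $X$, so it is contractible. Every number field of degree at
most $d$ embeds in $K$. But $X'(K)=X(k\otimes_\BQ K)$ maps to $X(k_v)$,
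which is empty. \qed

\subsection{Proof of Corollary \ref{COR3}}

Let $X=\{F_1=\dots=F_{46}=0\}\subset\A^M$ be given by Theorem \ref{THM1}
for $k=\BQ$, and put
\begin{equation}
X'=\{F_i(x)=\tau w_i,\ 1\le i\le46\}\subset\A^M\times\A^1\times\A^{46}.
\end{equation}
The morphism $\tau:X'\to\A^1$ is smooth. Its fibers are $\A^M$ for
$\tau\ne0$ and $X\times\A^{46}$ for $\tau=0$. They are contractible, so
$X'$ is acyclic. The open subset $\{\tau\ne0\}\cong\A^M\times\mathbb G_m$
shows that $X'$ is $\BQ$-rational. Its fundamental group is generated by
the boundary of a small disk transverse to $\{\tau=0\}$. So $X'$ is simply
connected, and hence contractible. The involution
$(x,\tau,w)\mapsto(x,-\tau,-w)$ has fixed locus $X\times\{0\}$, which has
no rational point. \qed

\end{document}
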